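\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\LL{\mathbb L}
\newcommand\DD{\mathbb D}
\newcommand\cN{\mathcal N}
\newcommand\cH{\mathcal H}
\newcommand\fM{\mathfrak M}
\newcommand\sH{\mathsf H}
\newcommand\sP{\mathsf P}
\newcommand\sK{\mathsf K}
\newcommand\sM{\mathsf M}
\newcommand\sG{\mathsf G}
\newcommand\sL{\mathsf L}
\newcommand\sY{\mathsf Y}
\newcommand\VW{\mathsf{VW}}
\newcommand\To{\longrightarrow}
\newcommand\vd{\operatorname{vd}}
\newcommand\vir{\operatorname{vir}}
\newcommand\vol{\operatorname{vol}}
\newcommand\gr{\operatorname{gr}}
\newcommand\DR{\operatorname{DR}}
\newcommand\Ob{\operatorname{Ob}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}
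\newcommand\Ext{\operatorname{Ext}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Virtual Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $(-1)$-shifted cotangent bundle has two signed Euler characteristics. The Behrend-weighted one comes from cohomology groups but is not deformation invariant. The one defined by virtual localisation is deformation invariant, and is the one used in Vafa-Witten theory, but it has had no Betti numbers.

We construct them. To a Vafa-Witten moduli space without strictly semistable points, of any rank on any smooth projective surface, we attach a two-variable \emph{virtual Hodge polynomial}. It
\begin{enumerate}
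\item is deformation invariant,
\item specialises to the $K$-theoretic and numerical Vafa-Witten invariants,
\item is the usual Hodge polynomial when all Higgs fields vanish,
\item satisfies Poincar\'e duality.
\end{enumerate}
The construction uses the properness of the Hitchin map. We show by example that there can be no virtual Betti numbers for arbitrary projective quasi-smooth schemes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a projective scheme with a quasi-smooth derived structure of virtual dimension $\vd$, and let $N=\Spec\Sym\Ob_M$ be its $(-1)$-shifted cotangent bundle. Jiang and Thomas \cite{JT} showed that the natural ways of localising the virtual cycle of $N$ to $M$ give just two numbers,
$$
\int_{[M]^{\vir}}c_{\vd}\big(\LL^{\vir}_M\big)\qquad\text{and}\qquad(-1)^{\vd}e(M).
$$
The first comes from virtual localisation and is deformation invariant. The second comes from the Behrend function \cite{Be} and is not. They asked which of the two belongs in the S-duality conjecture of \cite{VW}.

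The calculations of \cite{GK,TT} single out the first. Let $(S,\O_S(1))$ be a smooth polarised surface. Fix a rank $r>0$, a line bundle $L$ and an integer $c_2$ for which all Gieseker semistable Higgs pairs
$$
(\mathcal E,\phi),\qquad\det\mathcal E\cong L,\quad\phi\in\Hom(\mathcal E,\mathcal E\otimes K_S)_0,
$$
are stable. Their moduli space $\cN$ contains the moduli space $M$ of stable sheaves, and contains $N$ as an open set. Virtual localisation on $\cN$ defines the Vafa-Witten invariant $\VW\in\Q$ of \cite{TT}. Its $K$-theoretic refinement $\VW(t)$ \cite{Th1} is a virtual $\chi_{-t}$-genus.

This choice has a cost, pointed out in \cite{TT,Th1}. The Hodge module of vanishing cycles $\sP$ on $\cN$ \cite{BBDJS} has Betti and Hodge numbers, but they refine the Behrend-weighted invariant and they can jump in families. So when $S$ is of general type there has been no deformation invariant counterpart of the Poincar\'e and Hodge polynomials that one studies on del Pezzo and K3 surfaces.

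We show that $\sP$ does contain such a counterpart. Push it forward by the Hitchin map
$$
h\colon\cN\To B=\bigoplus_{j=2}^rH^0(K_S^j),
$$
and take the perverse cohomology modules $\cH^ih_*\sP$. The graded pieces of their de Rham complexes are $\C^*$-equivariant in a way explained in Section \ref{def}, so they have characters $\chi_t$. We define the \emph{virtual Hodge polynomial}
\begin{equation}\label{H}
\sH(\cN;t,z)\ :=\ t^{\vd/2}\sum_{i,p}z^i\,t^p\,\chi_t\big(B,\,\gr^F_p\DR\cH^ih_*\sP\big).
\end{equation}
It is essential that the same variable $t$ records both the Hodge filtration and the $\C^*$-weight. The coefficients of \eqref{H} are rational functions of $t^{1/2}$, regular at $t=1$, so we get \emph{virtual Betti numbers} $b_i^{\vir}\in\Q$ from
$$
\sH(\cN;1,z)=\sum_ib_i^{\vir}z^i.
$$

\begin{thm}\label{main}
For any $S$ and $(r,L,c_2)$ as above, the following hold.
\begin{enumerate}
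\item $\sH(\cN;t,z)$ is constant in connected algebraic families of $(S,\O_S(1),L)$ with no strictly semistable Higgs pairs.
\item $\sH(\cN;t,-1)=\VW(t)$. In particular $\sum_i(-1)^ib_i^{\vir}=\VW$.
\item If $\phi=0$ at every point of $\cN$ then $M$ is smooth and
$$
\sH(\cN;t,z)=\sum_{p,q}h^{p,q}(M)\,t^{\vd/2-p}z^{p+q-\vd}.
$$
\item $\sH(\cN;t^{-1},z^{-1})=\sH(\cN;t,z)$.
\item $b_i^{\vir}=b_{\vd+i}(M)$ for all $i>\dim(\cN\setminus M)+\dim B+1$.
\end{enumerate}
\end{thm}

The main point is (1). The modules $\cH^ih_*\sP$ are far from constant in families: the equation $s=0$ on a point gives $N=\C$ when $s=0$ and $N=\emptyset$ otherwise. Moreover the functions whose critical loci describe $\cN$ live on spaces with no proper map to $B$. We get around this by passing from a special fibre to a general one in finitely many steps, indexed by the exceptional curves of a blow up of the plane of (deformation parameter, value of the function). Each step can be pushed down to $B$, where it preserves every coefficient of \eqref{H}.

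The proof applies to open sets of shifted cotangent stacks which are projective over a cone; see Section \ref{constr}. In particular it gives virtual Hodge numbers to any projective quasi-smooth derived scheme with semiample obstruction sheaf. Some hypothesis of this kind is needed, by Example \ref{nogo}.

Virtual Betti numbers can be fractional or negative, so they are not the dimensions of vector spaces. For a very general quintic surface with $(r,L,c_2)=(2,K_S,1)$ we find in Example \ref{quintic} that
$$
\sH(\cN;1,z)=2^{-10}\big(z^{-2}-12+z^2\big).
$$
We do not determine the generating series of \eqref{H} over $c_2$, and we do not treat strictly semistable pairs.
\medskip

\noindent\textbf{Earlier work.} The motivic and cohomological refinements of \cite{Ji,Ki} refine the Behrend-weighted invariants. On the deformation invariant side, the virtual $\chi_y$-genus goes back to \cite{FG}, and \cite{GK,Th1,AKL} study what is the specialisation $z=-1$ of \eqref{H}. That $K$-theoretic and Hodge-theoretic invariants should be compared is an idea of Nekrasov-Okounkov \cite{NO} and Maulik; the case $\deg K_S<0$ is in \cite{Th1}.

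Grading by the perverse cohomology of a pushforward of $\sP$ is taken from Maulik-Toda's definition of Gopakumar-Vafa invariants \cite{MT}. Encoding vanishing cycles by a module on a product with $\A^1$ is taken from \cite{KoS}. Lemma \ref{spec} is a graded form of Sch\"urmann's specialisation theorem \cite{Sch}. Section \ref{inv} uses Sabbah's method of flattening a relative conormal space \cite{Sab}, and Lemma \ref{corner} is a variant of results in \cite{Mai,Ko,Na}. The local calculation in Section \ref{equal} is related to those of \cite{MSS}.
\medskip

\noindent\textbf{Plan.} Section \ref{constr} presents a smooth cover of $\cN$ as a single critical locus. In Section \ref{def} we make sense of \eqref{H} and prove (4). Sections \ref{inv} and \ref{equal} prove (1) and (2) respectively. Section \ref{ordinary} contains (3), (5) and the two examples.
\medskip

\noindent\textbf{Notation.} We work over $\C$. The letter $t$ denotes the character of $\C^*$ on a function of weight 1. ``Hodge module'' means algebraic mixed Hodge module \cite{Sa1,Sa2}. We use left $\mathcal D$-modules with increasing Hodge filtration $F$, so that $F_p(\sM(k))=F_{p-k}\sM$.

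The functors $\psi_f,\varphi_f$ of nearby and vanishing cycles along $f=0$ include all eigenvalues of monodromy and are shifted to be exact. They commute with $\cH^ih_*$ for $h$ projective. They also commute with $q^\dagger:=q^*[d]$ for $q$ smooth of relative dimension $d$. If $q$ is surjective with connected fibres then $q^\dagger$ is fully faithful on Hodge modules. The cone of $\operatorname{can}\colon\psi_f\sM\to\varphi_f\sM$ is the restriction of $\sM$ to $f^{-1}(0)$.

\section{The construction of $\sP$}\label{constr}

\subsection*{Admissible families}
Let $\Delta$ be a point or a smooth connected affine curve. An \emph{admissible family} over $\Delta$ consists of the following.
\begin{itemize}
\item A stack $\fM=[Q/G]$ of relative virtual dimension $\vd$. Here $G$ is connected and reductive, and $Q$ is a derived $G$-scheme, quasi-smooth and of finite type over $\Delta$, with a $G$-linearised ample line bundle.
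\item A $\C^*$-invariant open substack $\cN$ of the classical cone $\Spec\Sym\Ob_{\fM/\Delta}$ which is a scheme. The group $\C^*$ scales the fibres of the cone.
\item An equivariant projective morphism $h\colon\cN\to B\times\Delta$ over $\Delta$, with an equivariant relatively ample line bundle. Here $B$ is a vector space whose coordinates have weights $d_j>0$.
\end{itemize}
Each fibre $\cN_s$ is open in the truncation of $T^*[-1]\fM_s$. It therefore has a symmetric obstruction theory with $K$-theory class
\begin{equation}\label{class}
\LL-t\,\LL^\vee,
\end{equation}
where $\LL$ is the pullback of the cotangent complex of $\fM_s$.

For instance, let $M$ be a projective quasi-smooth derived scheme for which $\Sym^k\Ob_M$ is globally generated for some $k>0$. Its sections define a finite map $N\to M\times B$, so $N$ is admissible.

\subsection*{Example: Higgs pairs}
Take a family of $(S,\O_S(1),L)$ over $\Delta$. The sheaves underlying stable Higgs pairs of type $(r,L,c_2)$ are bounded, so are $k$-regular for some $k$. Let $Q$ be the derived moduli space of $k$-regular torsion free sheaves $\mathcal E$ of this type, together with an isomorphism $\det\mathcal E\cong L$ and a basis of $H^0(\mathcal E(k))$. Its truncation is a $\C^*$-torsor over a locally closed subscheme of a Quot scheme, and a determinant line bundle is ample on it. Let $G$ be the group of changes of basis modulo $\mu_r$.

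The tangent complex of $\fM=[Q/G]$ is $R\Hom(\mathcal E,\mathcal E)_0[1]$ \cite{STV}. So $\fM$ is quasi-smooth, with
$$
\vd=2rc_2-(r-1)c_1(L)^2-(r^2-1)\chi(\O_S).
$$
By Serre duality $\Spec\Sym\Ob$ is the stack of trace-free Higgs pairs on these sheaves, with scalar automorphisms removed. The Vafa-Witten moduli space $\cN$ is its stable locus, and the obstruction theory of \cite{TT} has class \eqref{class}. The Hitchin map is projective \cite{Yo}. Its target is a vector bundle over $\Delta$ by the invariance of plurigenera. So, locally on $\Delta$, we have an admissible family.

\subsection*{Global model}
Locally $\cN$ is a critical locus by \cite[Section 2]{JT}. We can make this global at the price of passing to a cover.

\begin{lem}\label{chart}
For any admissible family there are
\begin{itemize}
\item a quasi-projective $G\times\C^*$-variety $U$, smooth over $\Delta$,
\item a $G$-invariant function $W\colon U\to\C$ of weight $1$, with relative critical locus $Z$,
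\item an equivariant map $q\colon Z\to Z_1\to\cN$, where $Z\to Z_1$ is a composition of two affine bundles and $Z_1\to\cN$ is a $G$-torsor,
\end{itemize}
such that the relative tangent bundle $T_q$ is locally spanned by restrictions of vector fields on $U/\Delta$ which annihilate $W$.
\end{lem}

\begin{proof}
We use Jouanolou's trick. Choose finitely many sections of a power of the ample line bundle whose nonvanishing loci are affine and cover $Q$. The representation they generate gives an affine $G$-map from $Q$ to a projective space. Over projective space, the variety of pairs (line, complementary hyperplane) is an affine bundle with affine total space. Its pullback $Q''\to Q$ is therefore an affine derived $G$-scheme.

Embed $Q''$ equivariantly in $\Delta\times R$ for a representation $R$. Its normal bundle is a summand of $E\otimes\O$ for some representation $E$, because $Q''$ is affine and $G$ is reductive. Let $Q'\subset\Delta\times R\times E$ be the total space of this summand. The normal bundle of $Q'$ is then $E\otimes\O$.

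Lift $E^*$ equivariantly from the conormal bundle to the homotopy fibre of $\O_{\Delta\times R\times E}\to\O_{Q'}$. This gives an $E$-valued function $f$ and a closed embedding of $Q'$ into its derived zero locus. The embedding has vanishing cotangent complex, so is also open. Thus $Q'$ is the derived zero locus of $f\colon A\to E$ on an invariant open set $A\subset\Delta\times R\times E$. Put
$$
W\colon A\times E^*\To\C,\qquad W(a,e)=\langle e,f(a)\rangle.
$$
As in \cite{JT}, its relative critical locus is $\Spec\Sym\Ob_{Q'/\Delta}$. Since $Q'\to\fM$ is smooth, this is the pullback of $\Spec\Sym\Ob_{\fM/\Delta}$. Let $Z$ and $Z_1$ be the pullbacks of $\cN$ to $Q'$ and $Q$, and obtain $U$ from $A\times E^*$ by removing the rest of the critical locus.

The vector fields generating the $G$-action annihilate $W$. It remains to treat a local vertical vector field of $Q'\to Q$. This is an infinitesimal automorphism of the derived scheme $Q'$ over $\Delta$. Since the Koszul algebra of $f$ is a localisation of a semi-free $\O_\Delta$-algebra, the automorphism is represented by a derivation of it. Such a derivation is a vector field $\xi$ on $A/\Delta$ and a matrix $\Lambda$ with $\xi(f)=\Lambda f$. The vector field $(\xi,-\Lambda^*e)$ on $A\times E^*$ annihilates $W$. By functoriality of the cotangent complex, its restriction to $Z$ is the induced vertical vector field of $Z\to Z_1$.
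\end{proof}

From now on we fix such a model. Let $n$ and $d$ be the relative dimensions of $U\to\Delta$ and $q$, and let $m=\dim E$. Then
\begin{equation}\label{dims}
n=\vd+\,d+2m.
\end{equation}
By Euler's identity $W$ lies in the ideal $J$ of $Z$.

\begin{lem}\label{descent}
Let $\Delta'\to\Delta$ be a morphism of varieties, and let $\sG$ be a $G\times\C^*$-equivariant Hodge module on $U\times_\Delta\Delta'\times\A^1$ supported over $Z$. Suppose its underlying perverse sheaf is invariant under the local flows of all vector fields on $U/\Delta$ annihilating $W$. Then $\sG=q^\dagger\sG^\flat$ for a unique $\C^*$-equivariant Hodge module $\sG^\flat$ on $\cN\times_\Delta\Delta'\times\A^1$.
\end{lem}

Here invariance means that the pullbacks by the flow map and by the projection are isomorphic.

\begin{proof}
Compose the flows of vector fields forming a frame for the fibres of $q_1\colon Z\to Z_1$. This shows that the cohomology sheaves of $\sG$ are locally constant on these fibres. As $q_1$ is a topological fibre bundle with contractible fibres, $q_1^*q_{1*}\sG\to\sG$ is an isomorphism \cite[Proposition 2.7.8]{KS}. So $\sG$ descends to $Z_1$. Equivariance descends by full faithfulness, and $G$-equivariance then gives the descent to $\cN$.
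\end{proof}

\subsection*{The Hodge module}
Let $\Delta$ be a point. Shifted cotangent bundles have a canonical orientation, so \cite[Theorem 6.9]{BBDJS} gives a Hodge module $\sP$ on $\cN$. The symplectic form and orientation are compatible with smooth base change, and the orientation introduces no twist on a chart of the form $\langle e,f(a)\rangle$ \cite[Sections 2 and 4]{Ki}. We normalise the Tate twist so that
\begin{equation}\label{P}
q^\dagger\sP\ \cong\ \varphi_W\big(\Q^H_U[n]\big)(m).
\end{equation}
This property determines $\sP$.

The module $\sP$ need not be $\C^*$-equivariant, because $W$ is not invariant. To remedy this, let $w$ be a coordinate of weight 1 on $\A^1$, let $\lambda$ be a parameter of weight 0, and set
\begin{equation}\label{Y}
Y:=\{W=\lambda w\}\subset U\times\A^1_\lambda\times\A^1_w,\qquad\sY:=\Q^H_Y[\dim Y](m).
\end{equation}
As $Y$ is an invariant hypersurface, $\sY$ is an equivariant Hodge module.

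The module $\psi_\lambda\sY$ is the Verdier specialisation along $w=0$ of the constant module on the graph of $W$. Specialisation does not change $\varphi_w$ \cite[2.30]{Sa2}, so
\begin{equation}\label{sp}
\varphi_w\psi_\lambda\sY\ \cong\ q^\dagger\sP.
\end{equation}
The function $\lambda\colon Y\to\A^1$ is smooth except over $Z$, so $\varphi_\lambda\sY$ is supported over $Z$. The flows in Lemma \ref{descent} preserve $Y$ and $\lambda$. Therefore $\varphi_\lambda\sY=q^\dagger\sK$ for an equivariant Hodge module $\sK$ on $\cN\times\A^1$.

The fibre of $Y$ over $\lambda=0$ is $\{W=0\}\times\A^1$. So the cone of $\operatorname{can}\colon\psi_\lambda\sY\to\varphi_\lambda\sY$ is constant along $\A^1$, and $\varphi_w$ kills it. Hence
\begin{equation}\label{PK}
\sP\ \cong\ \varphi_w\sK.
\end{equation}

\section{The virtual Hodge polynomial}\label{def}

\subsection{Graded Hodge modules}
Let $X$ be a scheme embedded equivariantly in a smooth quasi-projective $\C^*$-variety. We call a Hodge module $\sM$ on $X$ \emph{graded} if $\sM\cong\varphi_w\sK$ for some equivariant Hodge module $\sK$ on $X\times\A^1$. Equivariant modules are graded: push them forward to $X\times\{0\}$. By \eqref{PK}, $\sP$ and the $\cH^ih_*\sP$ are graded.

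Let $V^\bullet\sK$ be the $V$-filtration along $w=0$, indexed so that $w\partial_w-\beta$ is nilpotent on $\gr_V^\beta$. By \cite[3.2.1]{Sa1} we have isomorphisms
\begin{align}
w&\colon F_pV^\beta\sK\xrightarrow{\ \sim\ }F_pV^{\beta+1}\sK&&(\beta>-1),\label{V1}\\
\partial_w&\colon F_p\gr_V^\beta\sK\xrightarrow{\ \sim\ }F_{p+1}\gr_V^{\beta-1}\sK&&(\beta<0),\label{V2}
\end{align}
and by definition
\begin{equation}\label{phi}
F_p\,\varphi_w\sK\ =\ F_{p+1}\gr_V^{-1}\sK\ \oplus\bigoplus_{-1<\beta<0}F_p\gr_V^\beta\sK.
\end{equation}

Let $\theta$ be the Euler vector field of the ambient space of $X$. On sections of $\sK$ of weight $k$, the operator $\theta+w\partial_w$ acts by $k$. So on their images in $\gr_V^\beta$, the operator $\theta$ has generalised eigenvalue $\alpha=k-\beta$. We grade $\sM$ by giving the generalised $\alpha$-eigenspace of $\theta$ the weight $\lfloor\alpha\rfloor$.

This grading is compatible with $F$ and does not depend on $\sK$. It agrees with the grading induced from $\sK$ when $\beta>-1$, and exceeds it by 1 when $\beta=-1$. Comparing with \eqref{phi}, we see that
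\begin{equation}\label{total}
\text{\emph{weight plus Hodge degree is the same in $\varphi_w\sK$ as in $V^{-1}\sK/V^0\sK$.}}
\end{equation}

The complexes $\gr^F_p\DR\sM$ now have equivariant coherent cohomology sheaves, and are acyclic for all but finitely many $p$. We set
$$
c_y(\sM):=\sum_py^p\big[\gr^F_p\DR\sM\big]\ \in\ K_0^{\C^*}(X)[y^{\pm1}].
$$
When $X$ is a vector space whose coordinates have positive weights $d_j$, we define the \emph{volume}
$$
\vol(\sM):=\chi_t\big(X,c_y(\sM)\big)\big|_{y=t}\ \in\ \Q(t).
$$
For example,
\begin{equation}\label{const}
\vol\big(\Q_X^H[\dim X]\big)=\prod_j\frac{t^{d_j-1}-1}{1-t^{d_j}}\,.
\end{equation}

In general $\gr^F\sM$ is a finitely generated bigraded module over the polynomial ring $\O(T^*X)$. If $\kappa(t,y)$ is the numerator of its Hilbert series then
$$
\chi_t\big(X,c_y(\sM)\big)=\kappa(t,y)\prod_j\frac{t^{d_j}y^{-1}}{1-t^{d_j}}\,.
$$
The support of $\gr^F\sM$ has codimension $\dim X$, so $\kappa$ vanishes to order at least $\dim X$ at $(1,1)$ \cite[Section 8.5]{MS}. Thus $\vol(\sM)$ is regular at $t=1$.

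\subsection{Two invariance properties of the volume}
Let $X$ still be a vector space with positive weights.

\begin{lem}\label{van}
If $\sK$ is an equivariant Hodge module on $X\times\A^1$ then $\vol(\varphi_w\sK)=\vol(\sK)$.
\end{lem}

\begin{proof}
For a subquotient $\sK'$ of the $V$-filtration write
$$
\gamma(\sK')=\sum_pt^p\chi_t\big(\gr_p^F\DR_X\sK'\big),
$$
where the de Rham complex is taken along $X$ only. By \eqref{V1}, the $p$th term of $\gamma(V^0\sK)$ is $(1-t)^{-1}$ times the $p$th term of $\gamma(V^0\sK/V^1\sK)$. So the sums defining $\gamma(V^0\sK)$ and $\gamma(V^{-1}\sK)$ are finite.

By \eqref{V2}, $\DR\sK$ is filtered quasi-isomorphic to the cone of
$$
\partial_w\colon\DR_X(V^0\sK)\To\DR_X(V^{-1}\sK)\,dw.
$$
The factor $dw$ raises the weight by 1 and lowers the Hodge degree by 1. So $\vol(\sK)=\gamma(V^{-1}\sK)-\gamma(V^0\sK)$, which is $\vol(\varphi_w\sK)$ by \eqref{total}.
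\end{proof}

\begin{lem}\label{spec}
Let $C$ be a smooth connected curve with trivial $\C^*$-action, $C^\circ\subset C$ a dense open set, and $\sM$ an equivariant Hodge module on $X\times C^\circ$. Let $v$ be a local coordinate at a point $c\in C$. Then $\vol(\psi_v\sM)$ is independent of $c$ and $v$.
\end{lem}

\begin{proof}
Extend $\sM$ equivariantly to $X\times C$ and take the $V$-filtration along $v=0$. Since the weights of $X$ are positive, each weight space of $\gr^F_pV^{>-1}\sM$ is a coherent $\O_C$-module. By \eqref{V1} it has no $v$-torsion, and its fibre at $c$ is the same weight space of $\gr_p^F(V^{>-1}\sM/V^{>0}\sM)$.

Now $\psi_v\sM=\bigoplus_{-1<\beta\le0}\gr_V^\beta\sM$ with the induced filtration. So the dimension of each weight space of $\gr_p^F\psi_v\sM$ is the generic rank over $C$ of that weight space of $\gr_p^F\sM$. These dimensions determine the volume.
\end{proof}

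\subsection{Definition and duality}
For a graded Hodge module $\sM$ on an admissible $\cN$ we put
$$
\sH(\sM):=t^{\vd/2}\sum_iz^i\vol\big(\cH^ih_*\sM\big).
$$
Then \eqref{H} is $\sH(\cN;t,z):=\sH(\sP)$. It does not depend on $h$. Indeed $h$ factors through a finite map $\Spec H^0(\O_\cN)\to B$, and finite pushforward is exact and preserves $\chi_t(\gr^F_p\DR)$.

\begin{rmk}
Suppose we set $y=1$ in place of $y=t$. Then we get the Euler characteristic of the de Rham cohomology of $\cH^ih_*\sP$, which lies in weight 0 by Cartan's formula. The alternating sum over $i$ is $\chi(\cN,\sP)$, the Behrend-weighted Euler characteristic. So the two kinds of localisation in \cite{JT} correspond to $y=1$ and $y=t$.
\end{rmk}

\begin{prop}\label{dual}
$\sH(\cN;t^{-1},z^{-1})=\sH(\cN;t,z)$.
\end{prop}

\begin{proof}
Over $\lambda\ne0$ the hypersurface \eqref{Y} is smooth of relative dimension $n$. So $\DD\psi_\lambda\sY\cong\psi_\lambda\sY(n-2m)$. Compose $\operatorname{can}\colon\psi_\lambda\sY\to q^\dagger\sK$ with its dual. Using \eqref{dims} and $\DD q^\dagger=q^\dagger\DD(d)$, the composition descends to a map
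$$
\DD\sK\To\sK(\vd).
$$
It becomes an isomorphism after applying $\varphi_w$, because $\operatorname{can}$ and its dual do. By Lemma \ref{van}, therefore,
$$
\vol\big(\DD\,\cH^{-i}h_*\sK\big)=\vol\big(\cH^ih_*\DD\sK\big)=t^{\vd}\vol\big(\cH^ih_*\sK\big).
$$
For any equivariant $\sM$, the complex $\gr^F_p\DR\DD\sM$ is the Grothendieck dual of $\gr^F_{-p}\DR\sM$ \cite[2.4]{Sa1}. On a vector space, Grothendieck duality changes the rational function $\chi_t$ to $\chi_{t^{-1}}$, as one checks on free modules. So the left hand side is $\vol(\cH^{-i}h_*\sK)$ evaluated at $t^{-1}$. Finally $\vol(\cH^ih_*\sK)=\vol(\cH^ih_*\sP)$ by \eqref{PK} and Lemma \ref{van}.
\end{proof}

\section{Deformation invariance}\label{inv}

\begin{thm}\label{definv}
In an admissible family over a curve $\Delta$, all fibres have the same virtual Hodge polynomial.
\end{thm}

This implies Theorem \ref{main}(1), since two points of a connected base are joined by a chain of curves.

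Fix a point $0\in\Delta$. It is enough to compare $\cN_0$ with the fibres over a Zariski neighbourhood of $0$, so we shrink $\Delta$ freely. Choose an \'etale coordinate $s$ on $\Delta$ vanishing only at $0$.

\subsection*{Blowing up the parameters}
The hypersurfaces $\{W=\lambda w\}$ now form a family over the surface $\Delta\times\A^1_\lambda$. They are smooth over
$$
\Sigma^\circ:=\{s\lambda\ne0\}.
$$
For $\sigma=(s,\lambda)\in\Sigma^\circ$ let $\Lambda_\sigma\subset\PP T^*(U_s\times\A^1_w)$ be the projectivised conormal bundle of the fibre $Y_\sigma$.

\begin{lem}\label{flat}
After shrinking $\Delta$ there is a modification $\Sigma\to\Delta\times\A^1_\lambda$, obtained by repeatedly blowing up nodes of the total transform of $\{s\lambda=0\}$, over which the $\Lambda_\sigma$ extend to a flat family of closed subschemes. For every $\sigma\in\Sigma$, the cone over $\Lambda_\sigma$ is isotropic.
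\end{lem}

\begin{proof}
The family is preserved by the action $(\lambda,w)\mapsto(c\lambda,c^{-1}w)$ of $\mathbb G_m$. Choose a $\mathbb G_m$-equivariant compactification of $\PP T^*(U\times\A^1_w/\Delta)$, projective over $\Delta$, and take the closure of the family over $\Sigma^\circ$. It is flat over a dense invariant open set, so over all of $\Sigma^\circ$ after shrinking $\Delta$.

We get an equivariant rational map from $\Delta\times\A^1_\lambda$ to a relative Hilbert scheme. Resolve it by repeatedly blowing up points of indeterminacy. At each stage these are finite in number, so are fixed by $\mathbb G_m$. After shrinking $\Delta$ they lie over $s=0$. But at each stage $\mathbb G_m$ acts nontrivially on every curve over $s=0$, and the only fixed points there are the nodes.

By flatness, every $\Lambda_\sigma$ is a limit of projectivised conormal varieties along a curve through $\sigma$. Such a limit is supported on a finite union of projectivised conormal varieties; see \cite{HMS,Sab}.
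\end{proof}

The complement of $\Sigma^\circ$ in $\Sigma$ is a chain of smooth curves
$$
E_0,\ E_1,\ \ldots,\ E_\ell.
$$
Here $E_0$ is the proper transform of $\{s=0\}$, and $E_\ell\cong\Delta$ is the proper transform of $\{\lambda=0\}$. The function $\lambda$ vanishes on every $E_j$ except $E_0$. Each node has local coordinates which are Laurent monomials in $s$ and $\lambda$.

From now on $Y$ denotes the hypersurface $\{W=\lambda w\}$ in $U\times_\Delta\Sigma\times\A^1_w$, and $\sY=\Q^H_Y[\dim Y](m)$.

\begin{lem}\label{corner}
Let $u,v$ be local coordinates at a point $\sigma\in\Sigma$ such that $\{uv\ne0\}\subset\Sigma^\circ$ near $\sigma$. Then there is an isomorphism of Hodge modules
$$
\psi_v\psi_u\sY\ \cong\ \psi_u\psi_v\sY.
$$
\end{lem}

\begin{proof}
Let $\sL$ be the variation of mixed Hodge structure on $\C^*$ spanned by the functions $x^{a/k}(\log x)^b$ with $0\le a,b<k$. For a Hodge module $\sM$, a function $f$, and $k$ sufficiently divisible, one has the standard formula
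$$
\psi_f\sM\cong\cH^{-1}i^*j_*(\sM\otimes f^*\sL);
$$
see for instance \cite{Ko}. Here $i$ and $j$ are the inclusions of $\{f=0\}$ and its complement, and $i^*j_*$ has cohomology only in degrees $-1$ and $0$.

Now let $j$ be the inclusion of $\{uv\ne0\}$, and let $j'$ be the inclusion of $\{u=0,\,v\ne0\}$ in $\{u=0\}$. Put $\sG=j_*(\sY\otimes u^*\sL\otimes v^*\sL)$. Adjunction gives a map of complexes of Hodge modules
\begin{equation}\label{adj}
\sG|_{u=v=0}\To\big(j'_*j'^*(\sG|_{u=0})\big)\big|_{v=0}\,.
\end{equation}
Applying $\cH^{-2}$ to the target gives $\psi_v\psi_u\sY$, while the source is symmetric in $u$ and $v$. So it suffices to show that \eqref{adj} is an isomorphism. We check this on the stalks of the underlying constructible complexes.

Take a point $x$ over $\sigma$, and trivialise $U\times\A^1_w\to\Delta$ analytically near $x$. Let $\rho$ be the squared distance from $x$ in coordinates on the fibre, and let $B_\epsilon=\{\rho<\epsilon\}$. For $\sigma'\in\Sigma^\circ$, a level set of $\rho$ fails to be transverse to $Y_{\sigma'}$ exactly where $[\partial\rho]\in\Lambda_{\sigma'}$.

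The cone over $\Lambda_\sigma$ is isotropic. So by the microlocal Bertini-Sard theorem \cite[Proposition 8.3.12]{KS}, for small $\epsilon$ the section $[\partial\rho]$ misses $\Lambda_\sigma$ over $\{0<\rho\le2\epsilon\}$. The family $\Lambda$ is closed. So by compactness $[\partial\rho]$ misses $\Lambda_{\sigma'}$ over $\{\epsilon\le\rho\le2\epsilon\}$ for all $\sigma'$ in a small bidisc $D$ around $\sigma$.

Let $D^\circ=D\cap\{uv\ne0\}$. By Ehresmann's theorem, the pushforward $R$ of $\sG$ from $B_{\epsilon'}\times D^\circ$ to $D^\circ$ has locally constant cohomology sheaves and is independent of $\epsilon'\in(\epsilon,2\epsilon)$. Letting $\epsilon'$ decrease to $\epsilon$, we find that the pushforward of $\sG$ from $\overline B_\epsilon\times D$ to $D$ is $j_*R$.

By proper base change, the cohomology of $\sG|_{u=0}$ on
$$
\overline B_\epsilon\times(D\cap\{u=0\})\qquad\text{and on}\qquad\overline B_\epsilon\times(D\cap\{u=0,\,v\ne0\})
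$$
is that of $(j_*R)|_{u=0}$ on the disc and on the punctured disc respectively. Since $R$ is locally constant, both equal $H^*(D^\circ,R)$, compatibly with restriction. Taking the limit over $\epsilon$ and $D$ shows that \eqref{adj} is an isomorphism at $x$.
\end{proof}

\subsection*{Moving along one curve}
For $u,v$ as in Lemma \ref{corner} define
$$
\Theta(u,v):=\varphi_w\psi_v\psi_u\sY.
$$
This is a Hodge module on the fibre of $U$ under $\sigma$, and
\begin{equation}\label{sym}
\Theta(u,v)\cong\Theta(v,u).
\end{equation}
If $\Theta(u,v)\cong q^\dagger\sM$ for a graded Hodge module $\sM$ on the corresponding fibre of $\cN$, then $\sM$ is unique and we write $\sH(u,v):=\sH(\sM)$. By \eqref{sym}, $\sH(v,u)$ is then defined and equal to $\sH(u,v)$.

\begin{lem}\label{move}
Let $j\ge1$, let $E_j^\circ$ be $E_j$ minus its nodes, and let $u$ be a Laurent monomial in $s,\lambda$ vanishing to order one on $E_j$. Consider all points $\sigma\in E_j$ and functions $v$ such that $u,v$ are coordinates at $\sigma$ as in Lemma \ref{corner}. Then $\sH(u,v)$ is defined, and is independent of $\sigma$ and $v$.
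\end{lem}

\begin{proof}
We argue as for \eqref{PK}. Since $\lambda=0$ on $E_j$, the restriction of $\sY$ over $E_j^\circ$ is constant along $\A^1_w$. So it is killed by $\varphi_w\psi_v$, and
$$
\Theta(u,v)\cong\varphi_w\psi_v\varphi_u\sY.
$$
The map $Y\to\Sigma$ is smooth except over $Z$, and the flows of Lemma \ref{descent} preserve $Y$ and $u$. So over $E_j^\circ$ we have $\varphi_u\sY=q^\dagger\sK_j$ for an equivariant Hodge module $\sK_j$ on $\cN\times_\Delta E_j^\circ\times\A^1_w$. Thus $\Theta(u,v)\cong q^\dagger\varphi_w\psi_v\sK_j$, and $\varphi_w\psi_v\sK_j$ is graded.

Having descended to $\cN$, we can use the projectivity of $h$. Together with Lemma \ref{van} it gives
$$
\vol\big(\cH^ih_*\varphi_w\psi_v\sK_j\big)=\vol\big(\varphi_w\psi_v\cH^ih_*\sK_j\big)=\vol\big(\psi_v\cH^ih_*\sK_j\big).
$$
Here $\cH^ih_*\sK_j$ is an equivariant Hodge module on $B\times\A^1_w\times E_j^\circ$. By Lemma \ref{spec} the last volume does not depend on $\sigma$ or $v$.
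\end{proof}

\subsection*{Moving along the chain}

\begin{proof}[Proof of Theorem \ref{definv}]
By Lemma \ref{move} and \eqref{sym}, the monomial coordinates at the node $E_{j-1}\cap E_j$ define a polynomial $\sH_j$, for $1\le j\le\ell$. Pick any point of $\Delta\setminus\{0\}$. Rescale $s$ to take the value 1 there, and call the fibre $\cN_1$. We show that
$$
\sH(\cN_0)=\sH_1=\dots=\sH_\ell=\sH(\cN_1).
$$

At the first node the coordinates are $\lambda$ and $v=s/\lambda^k$ for some $k$. The map $Y\to\Sigma$ is smooth where $\lambda\ne0$. So there $\psi_v\sY$ is the module \eqref{Y} of the fibre $U_0$. By \eqref{sp}, $\Theta(v,\lambda)\cong q^\dagger\sP_{\cN_0}$. Hence $\sH_1=\sH(\cN_0)$.

Next let $1\le j<\ell$. If $(u,v)$ are the monomial coordinates at one node of $E_j=\{u=0\}$, those at the other are $(u',v^{-1})$ with $u'=uv^k$ for some $k$. Applying Lemma \ref{move} to $u$ and to $u'$ at the point $v=1$ of $E_j$ gives
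$$
\sH_j=\sH(v-1,u),\qquad\sH_{j+1}=\sH(v-1,u').
$$
But $\psi_{v-1}\sY$ lives over the curve $v=1$, on which $u=u'$. So $\sH_j=\sH_{j+1}$.

At the last node the coordinates are $u=\lambda/s^k$ and $s$, for some $k$. Lemma \ref{move} on $E_\ell\cong\Delta$ gives $\sH_\ell=\sH(s-1,u)$ at our chosen point. On $s=1$ we have $u=\lambda$, so \eqref{sp} gives $\Theta(s-1,u)\cong q^\dagger\sP_{\cN_1}$. Hence $\sH_\ell=\sH(\cN_1)$.
\end{proof}

\begin{rmk}
When $B=0$ the theorem says that the numbers $\dim\gr^F_pH^i(\cN,\sP)$ are themselves deformation invariant. This applies to surfaces of Kodaira dimension $-\infty$ with any polarisation, however singular $\cN$ may be.
\end{rmk}

\section{Equality with the $K$-theoretic invariant}\label{equal}

Let $\Delta$ be a point. By \eqref{class} the virtual canonical bundle of $\cN$ has the square root $t^{-\vd/2}\det\LL$. So the symmetrised virtual structure sheaf of \cite{NO} is
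$$
\widehat\O^{\vir}_\cN=t^{-\vd/2}\det\LL\otimes\O^{\vir}_\cN.
$$

\begin{prop}\label{Kth}
We have $t^{\vd/2}\,c_y(\sP)\big|_{y=t}=\widehat\O^{\vir}_\cN$. Consequently
$$
\sH(\cN;t,-1)=\chi_t\big(\cN,\widehat\O^{\vir}_\cN\big).
$$
\end{prop}

For Higgs pairs the right hand side is $\VW(t)$, which does not depend on the choice of square root and specialises to $\VW$ at $t=1$ \cite{Th1}. This gives Theorem \ref{main}(2). For $N$ with $\Ob_M$ semiample, it shows that $\sH(N;1,-1)$ is the deformation invariant signed Euler characteristic of \cite{JT}.

\begin{proof}
The second statement follows from the first because $\gr^F\DR$ commutes with projective pushforward, which is strict \cite[2.3.7]{Sa1}, \cite[2.14]{Sa2}.

For the first we work on $Z$, since $q^*\colon K_0^{\C^*}(\cN)\to K_0^{G\times\C^*}(Z)$ is an isomorphism by homotopy invariance. Pullback multiplies $c_y$ by a factor which may become a zero divisor at $y=t$, so we begin by removing it.
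\smallskip

\emph{Step 1.} Let $\Omega'\subset\Omega_U|_Z$ be the annihilator of $T_q$. By Lemma \ref{chart} it contains the normal cone
$$
C=\Spec\bigoplus_pJ^p/J^{p+1},
$$
which is embedded in $\Omega_U|_Z$ by $dW$. Consider equivariant graded coherent sheaves $\mathcal F$ on $T^*U$ which are supported set-theoretically on $\Omega'$. By d\'evissage and restriction to the zero section of $\Omega'$, such a sheaf has a class
$$
\langle\mathcal F\rangle\in K_0^{G\times\C^*}(Z)[y^{\pm1}].
$$
Its derived restriction to the zero section of $T^*U$ is $\langle\mathcal F\rangle\cdot\Lambda_{-y}T_q$.

Write $\Phi=\varphi_W(\Q_U^H[n])$. We will see in Step 2 that $\gr^F\Phi$ is supported on $C$. So
$$
c_y(\Phi)=y^{-n}K_U\cdot\langle\gr^F\Phi\rangle\cdot\Lambda_{-y}T_q.
$$
On the other hand, up to the shift by $d$, the total cohomology sheaf of $\gr^F\DR q^\dagger\sP$ is obtained from that of $\gr^F\DR\sP$ by extension of scalars from $\Omega^\bullet_\cN$ to $\Omega^\bullet_Z$. This can be checked \'etale locally, where $q$ is a projection. Writing $K_q=\det\Omega_q$, we get
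$$
c_y(q^\dagger\sP)=q^*c_y(\sP)\cdot y^{-d}K_q\cdot\Lambda_{-y}T_q.
$$
Since $\Lambda_{-y}T_q$ is invertible as a power series in $y$, we may cancel it. By \eqref{P},
\begin{equation}\label{step1}
q^*c_y(\sP)=y^{m+d-n}K_UK_q^{-1}\cdot\langle\gr^F\Phi\rangle.
\end{equation}

\emph{Step 2.} We claim that $\langle\gr^F\Phi\rangle=\langle\O_C\rangle$ at $y=t$.

Let $\Gamma$ be the pushforward of $\Q^H_U[n]$ to $U\times\A^1_w$ by the graph of $W$, so that $\Phi=\varphi_w\Gamma$. Then $\gr^F\Gamma=\tau\O_U[\tau]$, where the symbol $\tau$ of $\partial_w$ has Hodge degree 1 and weight $-1$. A vector field $\xi$ on $U$ acts by $-\tau\xi(W)$, and $w$ acts by $W\in J$.

Put $R_\beta=\gr^FV^\beta\Gamma\subset\tau\O_U[\tau]$. It is coherent over $\gr^FV^0\mathcal D$ \cite[3.4.7]{Sa1}, so is finitely generated over the Rees algebra $\O_U[\tau J]$. By \eqref{V2},
$$
R_{-1}=\tau\O_U\oplus\tau R_0.
$$
Since $R_0\subset R_{-1}$, it follows that $\mathcal L:=\O_U[\tau^{-1}]\oplus R_0$ is a finitely generated module over $\mathcal R:=\O_U[\tau J,\tau^{-1}]$. It contains $\mathcal R$, and
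$$
\tau\mathcal L/\mathcal L=R_{-1}/R_0,\qquad\mathcal R/\tau^{-1}\mathcal R=\O_C.
$$
So $\gr^F\Phi$ is supported on $C$, and by \eqref{total} its class equals $\langle\mathcal L/\tau^{-1}\mathcal L\rangle$ at $y=t$.

The module $\mathcal L/\mathcal R$ is finitely generated and killed by a power of $\tau^{-1}$. It is therefore coherent on $T^*U$ and supported on $C$. The snake lemma for multiplication by $\tau^{-1}$ gives
$$
\langle\mathcal L/\tau^{-1}\mathcal L\rangle-\langle\O_C\rangle=(1-t/y)\langle\mathcal L/\mathcal R\rangle,
$$
which proves the claim.
\smallskip

\emph{Step 3.} At $y=t$, the class $\langle\O_C\rangle$ is the virtual structure sheaf of $Z$ for the obstruction theory $\{t\,(T_U/T_q)\to\Omega_U\}|_Z$. In $K$-theory we have
\begin{equation}\label{KK}
\Omega_U=\Omega_A+tE,\qquad q^*\LL=\Omega_A-E^*-\Omega_q.
\end{equation}
So this obstruction theory has class $q^*(\LL-t\LL^\vee)+\Omega_q$.

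We check that its virtual structure sheaf is $q^*\O^{\vir}_\cN$. Suppose a scheme is embedded in a smooth $A_1$ with ideal $I$, and has a perfect obstruction theory of class $\mathcal V$. By \cite{Th2} its virtual structure sheaf is the value at $x=1$ of the polynomial
\begin{equation}\label{fulton}
\Lambda_{-x}(\Omega_{A_1}-\mathcal V)\cdot\sum_px^p\big[I^p/I^{p+1}\big].
\end{equation}
Embed $\cN\subset A_1$ equivariantly. The normal cone of $Z\subset U\times A_1$ is an extension of $C$ by $T_{A_1}$. It is also an extension of $q^*C_{\cN/A_1}$ by $T_U/T_q$. Equating the two resulting expressions for its Hilbert series shows that \eqref{fulton} for $Z\subset U$ is the pullback of \eqref{fulton} for $\cN\subset A_1$.

Finally \eqref{KK} gives $K_UK_q^{-1}=t^mq^*\det\LL$. So by \eqref{dims}, setting $y=t$ in \eqref{step1} gives
\[
c_y(\sP)\big|_{y=t}=t^{-\vd}\det\LL\otimes\O_\cN^{\vir}.\qedhere
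\]
\end{proof}

\section{Ordinary Betti numbers}\label{ordinary}

Let $M\subset\fM$ be an open substack which is a projective scheme, and whose cone $N$ lies in $\cN$. For Higgs pairs we take the moduli space of stable sheaves. Kinjo's dimensional reduction theorem \cite{Ki} states that $\pi_!(\sP|_N)\cong\Q_M[\vd]$, where $\pi\colon N\to M$ is the projection.

If $\cN=M$ as sets then $\Ob_M=0$, so $M$ is smooth of dimension $\vd$. Kinjo's theorem and \eqref{P} give $\sP=\Q^H_M[\vd]$. Then $\cH^ih_*\sP$ is $H^{\vd+i}(M)$ placed at the origin, with volume $\sum_pt^{-p}h^{p,\vd+i-p}(M)$. This proves Theorem \ref{main}(3). Part (5) is the following.

\begin{prop}
Let $\delta=\dim(\cN\setminus M)$. Then $b_i^{\vir}=b_{\vd+i}(M)$ for $i>\delta+\dim B+1$.
\end{prop}

\begin{proof}
The fibres of $h$ over $B\setminus\{0\}$ have dimension at most $\delta$. So for $j>\delta$ the module $\cH^jh_*\sP$ is a vector space placed at the origin, of dimension $b_j^{\vir}$. The spectral sequence
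$$
H^a_c(B,\cH^jh_*\sP)\ \Longrightarrow\ H^{a+j}_c(\cN,\sP)
$$
is concentrated in $0\le a\le\dim B$, and in $a=0$ when $j>\delta$. So $b_i^{\vir}=\dim H^i_c(\cN,\sP)$ for $i>\delta+\dim B$.

Since $\sP$ is perverse and $\dim(\cN\setminus N)\le\delta$, we have $H_c^i(\cN\setminus N,\sP)=0$ for $i>\delta$. Hence for $i>\delta+1$,
\[
H^i_c(\cN,\sP)\cong H_c^i(N,\sP)\cong H^{\vd+i}(M).\qedhere
\]
\end{proof}

At the other extreme $M$ can be empty.

\begin{eg}\label{quintic}
Let $S$ be simply connected, with $K_S$ ample and generating $\operatorname{Pic}S$, and with $K_S^2\ge5$. Then $K_S^{\otimes2}$ is globally generated by Reider's theorem. Let $P_2=h^0(K_S^{\otimes2})$ and $g=K_S^2+1$. For $(r,L,c_2)=(2,K_S,1)$ we show that
\begin{equation}\label{answer}
\sH(\cN;1,z)=(-2)^{-P_2}\big(z^{-2}-2g+z^2\big).
\end{equation}

The Bogomolov inequality gives $M=\emptyset$. The $\C^*$-fixed pairs are $(I_x\otimes K_S)\oplus\O_S$ for $x\in S$, with $\phi$ the inclusion $I_x\otimes K_S\to K_S$. The tangent space of $\cN$ at such a pair is the sum of four weight spaces,
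$$
H^1(I_x\otimes K_S^{\otimes2})^*,\quad\Hom(I_x,\O_x),\quad\Ext^1(I_x,\O_x)^*,\quad H^0(I_x\otimes K_S^{\otimes2}),
$$
of dimensions $0$, $2$, $1$ and $P_2-1$.

Let $\mathcal S\to B$ be the universal family of spectral double covers $S_b$. It is smooth of dimension $P_2+2$. Sending $x\in S_b$ to the pushforward of $I_{x/S_b}\otimes K_S$ gives a proper injection $\mathcal S\to\cN$ whose image contains the fixed points. So $\cN$ is smooth along its fixed locus $S$. Every point flows to the fixed locus, so $\cN$ is smooth and connected, and $\cN=\mathcal S$. This is simply connected, so $\sP$ is a shifted and twisted constant module.

Now apply the decomposition theorem. A summand of $\cH^ih_*\sP$ with support of codimension $c$ contributes to $R^{2+i+c}h_*\Q$, so $i+c\le2$. The smooth fibres have $H^3=0$. The reducible fibres lie over squares of sections of $K_S$, which have codimension $g>1$, so $R^4h_*\Q$ has rank one in codimension one. Therefore $\cH^{\pm1}h_*\sP=0$, and $\cH^{\pm2}h_*\sP$ are constant of rank one. By \eqref{const}, $b^{\vir}_{\pm2}=(-2)^{-P_2}$.

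Finally $\mathcal S$ is cut out of $B\times\operatorname{Tot}(K_S)$ by a section of $K_S^{\otimes2}$ of weight 2. Localising to $S$ gives
$$
\VW=(-2)^{-P_2}\int_S\frac{2K_S\,(1+K_S+c_2(S))}{1+2K_S}=(-2)^{-P_2}(2-2g),
$$
as in \cite[Section 8]{TT}. Theorem \ref{main}(2) now gives \eqref{answer}. By contrast, the Behrend-weighted Euler characteristic is $(-1)^{P_2}e(S)$.
\end{eg}

We end by showing that the properness of $h$ cannot simply be dropped.

\begin{eg}\label{nogo}
Let $C\subset\PP^3$ be a smooth elliptic sextic, and let $C'$ be a disjoint union of two smooth plane cubics. By the Serre construction they are the zero loci of regular sections of rank 2 bundles $V$ and $V'$ with $c_1=4$ and $c_2=6$. So $[V]=[V']$ in $K^0(\PP^3)$. By Heller's criterion for equality in a Grothendieck group, there is a bundle $R$ such that $V\oplus R$ and $V'\oplus R$ are extensions of the same two bundles.

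On the projective completion $\PP(R\oplus\O)$ of $R$, the tautological section of $R(1)$ cuts out $\PP^3$. The tautological section of $\O(1)$ does not vanish there. So $C$ is the zero locus of a regular section of $(V\oplus R)(1)$, and likewise for $C'$. Scale the section to zero, deform $V\oplus R$ to $V'\oplus R$ through the split extension, and scale the other section back up.

Taking derived zero loci connects $C$ to $C'$ by families of projective quasi-smooth derived schemes of virtual dimension 1. But $b_0(C)=1$ and $b_0(C')=2$. So no deformation invariant of all such schemes restricts to the Poincar\'e polynomial on smooth ones. For sheaves on a surface, it is the completion of $N$ by Higgs pairs with unstable underlying sheaf that makes Theorem \ref{main} possible.
\end{eg}

\end{document}
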